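\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{ques}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\pf}{\mathfrak p}
\newcommand{\qf}{\mathfrak q}
\newcommand{\kk}{\mathbf k}

\begin{document}

\title[Rips Complexes of Groups]{On the homotopy type of Rips complexes of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a torsion-free group has a contractible Rips complex if and only if it has a finite classifying space. More generally, let $G$ be torsion-free and not virtually abelian. Then every connected simplicial complex $X$ with a free cocompact $G$-action is equivariantly homotopy equivalent to the clique complex of a Cayley graph of $G$, and this clique complex can be chosen of dimension $\max\{\dim X,2\}$. The Cayley graph is obtained from a graph of multichains by identifying vertices and filling the resulting loops by interleaving chains.
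\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group and $S=S^{-1}$ a finite generating set with $1\notin S$. For a graph $\Gamma$ we write $\Delta(\Gamma)$ for its clique complex, and we write $\Delta(G,S)$ for the clique complex of the Cayley graph with edges $\{g,gs\}$, $s\in S$. The Rips complex of $(G,S)$ at scale $t\geq1$ consists of the subsets of $G$ of diameter at most $t$ in the word metric. It equals $\Delta(G,S')$, where $S'$ is the set of non-trivial elements of length at most $t$. Thus the \emph{Rips complexes of $G$}, over all generating sets and scales, are exactly the complexes $\Delta(G,S)$.

A torsion-free group acts freely and cocompactly on each of its Rips complexes. If one of them is contractible, then the group is of \emph{type $F$}, that is, it has a finite classifying space. Rips showed that for hyperbolic groups the complexes are contractible at large scales (see \cite{Gr}). The problem of finding the groups with a contractible Rips complex was taken up by Zaremsky \cite{Za1,Za2}, whose methods cover $\mathrm{CAT}(0)$ groups. Garside groups are further examples \cite{CMW}, and the standard word metric on $\ZZ^n$ was treated by Virk \cite{Vi}. These results rest on non-positive curvature or on a lattice order. For an arbitrary group of type $F$ the standard theory (see \cite{Br}) shows only that the homotopy of each Rips complex dies in a larger one. To our knowledge it has been open whether type $F$ suffices for a contractible Rips complex. We show that it does.

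\begin{theorem}\label{thm:F}
For a torsion-free group $G$ the following are equivalent.
\begin{itemize}
\item[(1)] $G$ is of type $F$.
\item[(2)] $\Delta(G,S)$ is contractible for some finite generating set $S$.
\end{itemize}
\end{theorem}

The theorem applies for example to torsion-free polycyclic groups, to Baumslag--Solitar groups, and to the torsion-free subgroups of finite index in $\mathrm{SL}_n(\ZZ)$, in mapping class groups and in $\mathrm{Out}(F_n)$. The set $S$ is constructed in the proof. We make no claim about the Rips complexes of a generating set given in advance.

Apart from the known case of virtually abelian groups, Theorem \ref{thm:F} follows from a description of all equivariant homotopy types of Rips complexes.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated torsion-free group which is not virtually abelian. Let $X$ be a connected simplicial complex on which $G$ acts simplicially, freely and cocompactly. Then there is a finite generating set $S$ such that $\Delta(G,S)$ is $G$-homotopy equivalent to $X$ and has dimension $\max\{\dim X,2\}$.
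\end{theorem}

In particular, if such a group has a finite classifying space of dimension $n\geq2$, then it has a contractible Rips complex of dimension $n$. The conclusion of Theorem \ref{thm:main} fails for $G=\ZZ$ (see Example \ref{ex:Z}).

Other finiteness properties are detected by a single Rips complex as well. Recall that $G$ is of type $F_n$ if it has a classifying space with finite $n$-skeleton, and of type $FH$ if it acts freely and cocompactly on an acyclic complex.

\begin{cor}\label{cor:Fn}
Let $G$ be torsion-free and $n\geq2$. Then $G$ is of type $F_n$ if and only if it has an $(n-1)$-connected Rips complex. It is of type $FH$ if and only if it has an acyclic Rips complex.
\end{cor}

Nazir and Welker \cite{NW} produce clique complexes of prescribed topology by interleaving chains according to a fixed pattern. For $\ZZ^n$ their construction already yields a contractible Rips complex (see Example \ref{ex:Zn}). In general it yields a clique complex with many orbits of vertices, whereas a Cayley graph has only one. We identify the orbits at random. This creates loops, which have to be filled without new vertices and without unwanted cliques. For that we interleave the two parts of each loop according to a suitable pattern.

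Random identification of vertices, controlled by the Lov\'asz Local Lemma, was used by Newman \cite{Ne} to build small complexes with large torsion. Leemann and de la Salle \cite{LS} use generic generators to control the triangles of a Cayley graph. Our estimates for equations in groups follow Tointon \cite{To}; see also \cite{ABGK}.

In Section \ref{sec:basic} we construct the complexes and classify their sets of at most three edges. Section \ref{sec:top} contains the proofs of Theorem \ref{thm:main}, Theorem \ref{thm:F} and Corollary \ref{cor:Fn}. Examples and questions are collected in Section \ref{sec:final}.

\section{Complexes built by interleaving chains}\label{sec:basic}

We write $[n]=\{1,\dots,n\}$. A simplicial complex is \emph{flag} if it is the clique complex of its graph. For a poset $P$ let $\Gamma_r(P)$ be the graph whose vertices are the multichains $\pf:p_1\leq\cdots\leq p_r$. Two distinct multichains $\pf,\qf$ are adjacent if, possibly after exchanging them,
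\begin{equation}\label{eq:inter}
p_1\leq q_1\leq p_2\leq q_2\leq\cdots\leq p_r\leq q_r.
\end{equation}
This is the graph of \cite{NW} for the pattern $\imath(t)=2t-1$. By \cite[Theorem 1.1 and Proposition 3.1]{NW}, for finite $P$ the map $\pf\mapsto\frac1r(p_1+\cdots+p_r)$ identifies $\Delta(\Gamma_r(P))$ with a subdivision of the order complex of $P$. It is the edgewise subdivision of \cite{EG}. The entries of the multichains in a clique form a finite chain, so the statement extends to infinite $P$.

\begin{example}\label{ex:Zn}
Let $P=\{0<1<\cdots<n\}$ and encode $\pf$ by the vector with coordinates $\#\{i:p_i\geq j\}$, $j\in[n]$. Then \eqref{eq:inter} says that two such vectors differ by a $0/1$-vector. Let $S$ consist of the non-zero $0/1$-vectors and their negatives. Then $\Delta(\Gamma_r(P))$ is an induced subcomplex of $\Delta(\ZZ^n,S)$, and every finite subcomplex lies in a translate of it for large $r$. Hence $\Delta(\ZZ^n,S)$ is contractible.
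\end{example}

\begin{lemma}\label{lem:quot}
Let $G$ act freely on a $d$-dimensional simplicial complex $X'$ with poset of non-empty faces $P$, and let $r=3d+4$. Then $Y=\Delta(\Gamma_r(P))$ is an equivariant subdivision of $X'$, and $Y/G$ is a flag simplicial complex.
\end{lemma}

\begin{proof}
The first assertion holds since the order complex of $P$ is the barycentric subdivision of $X'$.

In \eqref{eq:inter} the occurrences of a given face are consecutive. So its multiplicities in adjacent multichains differ by at most one. Every $r$-multichain $\pf$ contains some face $F$ at least four times. If $g\pf$ has distance at most three from $\pf$, then it contains both $F$ and $gF$. These faces are comparable and of equal dimension, so $gF=F$ and $g=1$. Thus distinct vertices in one orbit have distance at least four. It follows that the quotient graph has no loops or multiple edges, and that each of its cliques lifts to a clique of $Y$, uniquely up to the action of $G$.
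\end{proof}

For the rest of this section let $G$ and $X$ be as in Theorem \ref{thm:main}. Put $d=\max\{\dim X,2\}$ and $r=3d+4$. Fix a symmetric set of non-trivial generators $a_1,\dots,a_q$ of $G$. We call a finite non-empty set $T\subseteq G\setminus\{1\}$ \emph{constructible} if it can be ordered so that each element is some $a_i$ or a product of two earlier, possibly equal, elements.

Suppose that $K=Y/G$ is as in Lemma \ref{lem:quot} and that a lift $\tilde x$ of each vertex $x$ of $K$ has been chosen. For an oriented edge $(x,y)$ of $K$ let $h(x,y)\in G$ be the element for which $\tilde x$ is adjacent to $h(x,y)\tilde y$. The \emph{holonomy} $h(\tau)$ of an edge path $\tau$ is the product of these elements along $\tau$.

\begin{lemma}\label{lem:petals}
There is an integer $C\geq2$, depending only on $X$ and the $a_i$, with the following property. Let $T$ be constructible and let $N_\gamma\geq2|T|$ be integers for $\gamma\in T$. Then there is a $d$-dimensional free $G$-complex $Y$, $G$-homotopy equivalent to $X$, such that $K=Y/G$ is a flag simplicial complex with a vertex $o$ and the following hold.
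\begin{enumerate}
\item $K$ has at most $C\sum_\gamma N_\gamma$ vertices. Each vertex other than $o$ has degree at most $C$ and distance at most $C$ from $o$.
\item Every edge of $K$ lies in a triangle.
\item For each $\gamma\in T$ there are $N_\gamma$ oriented induced cycles of length $4r$ in $K$, based at $o$ and of holonomy $\gamma$. We call them \emph{petals}. Any two petals meet only in $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a vertex $\tilde o$ of $X$ and, for each $i$, a simple path from $\tilde o$ to $a_i\tilde o$. Attach to every edge of $X$ a triangle with a new third vertex.

Now run through $T$ in its given order. For $\gamma\in T$ we add, one after the other, $N_\gamma$ paths of length two from $\tilde o$ to $\gamma\tilde o$, each with a new middle vertex. Each new path is paired with an older path with the same endpoints, as follows.
\begin{itemize}
\item A path other than the first one for $\gamma$ is paired with its predecessor.
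\item If $\gamma=a_i$, the first path is paired with the fixed path in $X$.
\item Otherwise $\gamma=\gamma'\gamma''$ for earlier elements $\gamma',\gamma''$. The first path is paired with the concatenation of a path for $\gamma'$ and the $\gamma'$-translate of a path for $\gamma''$. Since all $N_\gamma\geq2|T|$, we can avoid using any path twice as such a factor.
\end{itemize}
As $1\notin T$, the two paths of a pair form a simple cycle. We add the cone over this cycle with a new apex, together with all its $G$-translates. Each cone is a disc which deformation retracts onto the older path. Hence the resulting complex $X'$ deformation retracts equivariantly onto $X$. It has dimension $d$, and all its maximal simplices have dimension at least two.

Let $Y$ be the subdivision of $X'$ from Lemma \ref{lem:quot}, and let $o$ be the image of $\tilde o$. Then (2) is clear.

In this paragraph ``bounded'' means bounded in terms of $X$ and the $a_i$. Each new path contributes a bounded number of orbits of simplices. Every vertex of $X'$ has bounded distance from $G\tilde o$. Every face of $X'$, except for the vertices in $G\tilde o$, is comparable with a bounded number of faces. All entries of two adjacent multichains are comparable, so (1) follows.

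Each new path is subdivided in $Y$ into $4r$ edges and projects to a cycle of holonomy $\gamma$. These cycles meet only in $o$. Suppose that both ends of an edge of $Y$ lie on translates of one new path. The largest entry of the two multichains is a face of one of these translates, and then the edge lies in that translate. So the cycles are induced.
\end{proof}

We next fix the parameters. Set
\[
R=3(C+8r),\qquad L=3R+7.
\]
Let $c_1,\dots,c_n$ be a sequence of non-trivial elements of $G$, to be specified in Section \ref{sec:top}, and extend it periodically. Let $A$ be a large multiple of $n$ and put $N=A^{R+1}$. The notation $O(\cdot)$ refers to $A\to\infty$ with all earlier choices fixed. With $z=a_1$ define
\[
\gamma_{0,k}=c_k,\qquad \gamma_{j,k}=z^{kA^{j-1}}\qquad (j\in[L],\ k\in[A]).
\]
Let $T$ consist of the $a_i$, the $\gamma_{j,k}$, and the non-empty prefixes of one shortest word for each $c_i$. This set is constructible. For large $A$ we have $|T|\leq(L+1)A$ and $N\geq2|T|$.

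Apply Lemma \ref{lem:petals} with $N_\gamma=N\cdot(1+\#\{(j,k):\gamma_{j,k}=\gamma\})$. We obtain a complex $K$ and disjoint families $\mathcal P_{j,k}$, each consisting of $N$ petals of holonomy $\gamma_{j,k}$. The set $V$ of vertices of $K$ other than $o$ satisfies
\begin{equation}\label{eq:V}
|V|\leq2C(L+1)AN=O(A^{R+2}).
\end{equation}
We write $K-o$ for the graph induced on $V$. The \emph{midpoint} of a petal is its vertex opposite to $o$.

\begin{lemma}\label{lem:guide}
For large $A$ one can choose petals $\pi(v,j,k)\in\mathcal P_{j,k}$, for $v\in V$, $0\leq j\leq L$ and $k\in[A]$, with the following properties.
\begin{enumerate}
\item Each petal is chosen at most $4C(L+1)A$ times.
\item Add to $K-o$, for each $(v,j,k)$, a \emph{guide edge} from $v$ to the midpoint of $\pi(v,j,k)$. The resulting graph $H$ is simple, and no cycle of length at most $R$ in $H$ contains a guide edge.
\end{enumerate}
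\end{lemma}

\begin{proof}
We treat the triples one at a time and maintain (1). All degrees in the current graph are then $O(A)$. So only $O(A^R)$ petals have their midpoint within distance $R$ of $v$. By \eqref{eq:V} at most $N/2$ petals of $\mathcal P_{j,k}$ have reached the bound in (1). As $N=A^{R+1}$, some petal of $\mathcal P_{j,k}$ is of neither kind, and we choose it.
\end{proof}

For $v\in V$ fix a \emph{stem} $\sigma_v$ from $v$ to $o$. If $v$ is not adjacent to $o$, it is a shortest path. Otherwise it is a path of length two, which exists by Lemma \ref{lem:petals}(2).

Let $\kk=(\kk_v)_{v\in V}$ be a family of tuples $\kk_v=(k_{v,0},\dots,k_{v,L})\in[A]^{L+1}$. The \emph{tether} of $v$ is the path
\[
\tau_v=\sigma_v\cdot\pi(v,0,k_{v,0})\cdots\pi(v,L,k_{v,L})
\]
from $v$ to $o$. Deleting $o$ splits it into $L+2$ \emph{blocks}, one from the stem and one from each petal. Each block is an induced path in $K-o$. By Lemma \ref{lem:guide}(2) the blocks of $\tau_v$ are disjoint. In particular $\tau_v$ uses no edge twice.

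Let $D_v$ be a polygon whose boundary is the abstract path $\tau_v$ with its two endpoints glued to one corner. We triangulate $D_v$ without new vertices. First cut off each intermediate visit to $o$ by a diagonal, which we call a \emph{bridge}. List the corners of the remaining polygon along $\tau_v$ as
\[
v=x_1,\ x_2,\ \dots,\ x_\ell,\ y_m,\ \dots,\ y_2,\ y_1,
\]
where $x_\ell$ is the last vertex in the block of the first petal. The side from $y_1$ to $x_1$ is the edge $y_1o$ of $K$. Now interleave the two chains in the order
\[
x_1,\ y_1,\ x_2,\ y_2,\ x_3,\ x_4,\ \dots,\ x_{\ell-1},\ y_3,\ y_4,\ \dots,\ y_m,\ x_\ell,
\]
and join each term to the latest preceding term of the other chain. This triangulates the remaining polygon by the diagonals
\[
x_2y_1,\qquad x_iy_2\quad(2\leq i\leq\ell-1),\qquad x_{\ell-1}y_j\quad(3\leq j\leq m).
\]
Since petals are induced, neither $y_2$ nor $x_{\ell-1}$ is adjacent to $o$. So the diagonals of $D_v$, bridges included, have two properties.
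\begin{itemize}
\item[(D1)] The ends of a diagonal lie in different blocks, and neither is $v$.
\item[(D2)] If both ends of a diagonal are adjacent to $o$ in $K$, then it is a bridge or it is $x_2y_1$.
\end{itemize}

Let $Z=Z(\kk)$ be the cell complex obtained from $K$ by identifying all vertices to one point and attaching each triangulated polygon $D_v$ along $\tau_v$. An edge of $Z$ is an edge of $K$ or a diagonal of some $D_v$. In the second case we call $v$ its \emph{owner}. In both cases its \emph{ends} are the two distinct vertices of $K$ which it joins before the identification.

Let $E$ be a set of edges of $Z$. A vertex $u\in V$ is a \emph{free end} for $E$ if it is an end of exactly one edge of $E$ and owns no edge of $E$. We call $E$ \emph{exceptional} if for some $v$, in the notation for $D_v$,
\[
E=\{x_2y_1,\ x_2o,\ y_1o\}\qquad\text{or}\qquad E=\{x_2x_3,\ x_2v,\ x_3o\}.
\]
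Here the first edge is a diagonal of $D_v$ and the other two are edges of $K$. In the second set $x_2x_3$ is a bridge.

\begin{lemma}\label{lem:free}
Let $E$ be a non-empty set of edges of $Z$.
\begin{enumerate}
\item If $|E|\leq2$, then some edge of $E$ has a free end, and every diagonal in $E$ has one.
\item If $|E|=3$ and there is no free end, then $E$ is the set of sides of a triangle of $Z$, or $E$ is exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|E|\leq3$. We form a subgraph $U$ of $H$. For each diagonal in $E$ include the stem block of its owner, the petal blocks containing its ends, and the guide edges from the owner to these petals. For each edge of $K$ in $E$ include its part in $K-o$, which is an edge or a vertex.

The graph $U$ has at most $R$ edges, so no guide edge lies on a cycle of $U$. Contracting all other edges therefore gives a forest, whose vertices we call \emph{nodes}. The guide edges of an owner $v$ form a star centred at the node of $v$. Different blocks of $\tau_v$ in $U$ lie in different nodes. By (D1) the ends of a diagonal lie in two different nodes of its owner's star. Every leaf of that star contains an end of one of the owner's diagonals. Stars of different owners have no common edge, so they share at most one node.

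\smallskip\noindent\textsf{Case 1:} There is no owner.

Then $E$ is a forest or a $3$-cycle in $K$. A forest has at least two leaves, and a leaf other than $o$ is a free end. A $3$-cycle bounds a triangle, since $K$ is flag.

\smallskip\noindent\textsf{Case 2:} There are three owners.

Take a leaf of the forest of nodes. It lies in exactly one star and contains an end of the corresponding diagonal. This end is free.

\smallskip\noindent\textsf{Case 3:} There are two owners.

Each diagonal has an end in a node outside the star of the other owner. Such an end is not an owner, and it is not an end of a diagonal of the other owner. This proves (1). If $E$ consists of three diagonals, one owner has only one of them, and that diagonal has a free end. If $E$ consists of two diagonals and an edge of $K$, the two ends just found lie in different nodes. The edge of $K$ meets only one node, so one of them is free.

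\smallskip\noindent\textsf{Case 4:} There is one owner $v$.

Let $xy\in E$ be a diagonal. Then $x,y\notin\{o,v\}$, and no other edge of $E$ has both $x$ and $y$ as ends. This proves (1). Suppose that $|E|=3$ and there is no free end. Then $E=\{xy,xu,yu'\}$, where $u=u'$ or $\{u,u'\}=\{o,v\}$.

Assume $u=u'\in V$. The edges $xu$ and $yu$ are not both in $K$, since $x$ and $y$ lie in different nodes. Thus $u$ is an end of a diagonal. An edge of $K$ in $E$ then has both ends in one block. As blocks are induced, it is a side of $D_v$. So $E$ is a $3$-cycle in the triangulated polygon $D_v$, and it bounds a triangle.

Assume $u=u'=o$. By (D2) either $xy$ is a bridge and $E$ bounds a triangle, or $xy=x_2y_1$ and $E$ is exceptional.

Finally assume, without loss of generality, $u=v$ and $u'=o$. By (D1) the edge $xv$ is in $K$. So $x$ lies in the stem block, and $x=x_2$ because this block is induced. The diagonals at $x_2$ are $x_2y_1$, $x_2y_2$ and possibly a bridge $x_2x_3$. Since $y$ is adjacent to $o$, we have $y\neq y_2$. If $y=y_1$, then $E$ bounds the triangle $x_1x_2y_1$. Otherwise $E$ is exceptional.
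\end{proof}

\section{Topology of Rips Complexes}\label{sec:top}

We keep the notation of Section \ref{sec:basic}. Put $g_o=1$, and for $v\in V$ put
\begin{equation}\label{eq:g}
g_v=h(\tau_v)=h(\sigma_v)\,c_{k_{v,0}}\,z^{k_{v,1}+k_{v,2}A+\cdots+k_{v,L}A^{L-1}}.
\end{equation}
For a diagonal of $D_v$ oriented from $x$ to $y$, let $h(x,y)$ be the holonomy of the part of $\tau_v$ between these vertices, traversed from $x$ to $y$. The \emph{label} of an oriented edge of $Z$ with ends $x,y$ is
\begin{equation}\label{eq:s}
s(x,y)=g_x^{-1}\,h(x,y)\,g_y.
\end{equation}
Let $S$ be the set of all labels. The labels along $\tau_v$ have product $g_v^{-1}h(\tau_v)g_o=1$. It follows that the labels around every triangle of $Z$ have product $1$. Hence they define a $G$-cover $\widetilde Z$ of $Z$ with vertex set $G$, in which an oriented edge $e$ lifts to the edges from $g$ to $g\,s(e)$.

A \emph{word} is a sequence of one, two or three oriented edges of $Z$ which does not contain an edge together with its reverse. Its \emph{value} is the product of its labels. We call $\kk$ \emph{good} if every word of value $1$ runs around the boundary of a triangle of $Z$.

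\begin{prop}\label{prop:fold}
The complex $\widetilde Z$ has dimension $d$ and is $G$-homotopy equivalent to $X$. If $\kk$ is good, then $S$ generates $G$ and $\widetilde Z$ is $G$-isomorphic to $\Delta(G,S)$.
\end{prop}

\begin{proof}
For each $v\in V$ attach to $K$ an arc from $o$ to $v$, and then a disc along the loop formed by $\tau_v$ and this arc. The result deformation retracts onto $K$. The arcs form a tree, and contracting this tree gives $Z$. So the natural map $K\to Z$ is a homotopy equivalence. By \eqref{eq:s} it is covered by a $G$-map $Y\to\widetilde Z$ with $g\tilde x\mapsto gg_x$, which is therefore a $G$-homotopy equivalence. In particular $\widetilde Z$ is connected and $S$ generates $G$. Clearly $\dim Z=d$.

Let $\kk$ be good. Words of length one and two show that the labels are non-trivial and that distinct oriented edges have distinct labels. So the graph of $\widetilde Z$ is the Cayley graph of $(G,S)$, and the vertices of each cell are distinct and form a clique. A cell of positive dimension in $Z$ is determined by its edges. Hence a cell of $\widetilde Z$ is determined by its vertices. Words of length three show that every $3$-clique spans a triangle. It remains to show that a clique $Q$ with at least four elements spans a cell.

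Suppose that $g_1,\dots,g_4\in Q$ are distinct and that $g_1g_2$ lifts a diagonal of $D_v$. A lifted diagonal lies in exactly two triangles, both in the same lift of $D_v$. So $g_1g_2g_3$ and $g_1g_2g_4$ form a quadrilateral in such a lift. Since $D_v$ has more than four sides, one side of this quadrilateral is a diagonal, say $g_1g_3$. Then $g_1g_3g_4$ is the second triangle on $g_1g_3$. We obtain three consecutive triangles at one corner of $D_v$. They have four distinct edges at this corner, two of which lift to $g_1g_4$. This is impossible, since distinct edges of $D_v$ are distinct in $Z$.

Thus all edges and triangles of $Q$ are lifts of simplices of $K$. Fix $g\in Q$. Any two edges of $Q$ leaving $g$ lie in a triangle. So they project to oriented edges of $K$ with a common initial vertex $x_g$. The vertices $x_g$, $g\in Q$, are distinct and pairwise adjacent in $K$. They span a simplex because $K$ is flag, and one lift of this simplex has vertex set $Q$.
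\end{proof}

We will find a good $\kk$ at random. A triangle with labels $a,b,(ab)^{-1}$ forces an unwanted second triangle when $ab=ba$ or $a^2b^2=1$. The next lemma makes such relations unlikely. Its first inequality follows the argument of \cite{To}, and versions of the second appear in \cite{ABGK,LS}. We give a proof because we need both uniformly in the constants.

\begin{lemma}\label{lem:measure}
Let $G$ be finitely generated and not virtually abelian, and let $\varepsilon>0$. There is a finite sequence $c_1,\dots,c_n$ in $G\setminus\{1\}$ with the following property. If $c,c'$ are independent uniformly chosen terms, then for all $\alpha,\beta,\alpha',\beta',\gamma\in G$
\[
\Pr\big(\alpha c\beta\text{ commutes with }\alpha'c'\beta'\big)\leq\varepsilon,\qquad
\Pr\big((\alpha c\beta)^2=\gamma\big)\leq\varepsilon.
\]
\end{lemma}

\begin{proof}
Let $M\geq4$ be an integer and $t=2qM^4$. Let $W$ be a product of $t$ independent factors, each equal to $1$ with probability $\frac12$ and to each $a_i$ with probability $\frac1{2q}$. Let $W'$ be an independent copy of $W$.

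\smallskip\noindent\textsf{Claim 1:} If $B\leq G$ has index at least $M$, possibly infinite, then $\Pr(\alpha W\beta\in B)\leq2/M$.

\smallskip
After conjugating $B$ it suffices to bound the distribution $f$ of the coset $WB\in G/B$. The Markov operator $\Pi$ of the walk on $\ell^2(G/B)$ is self-adjoint with spectrum in $[0,1]$, and $f=\Pi^t\delta_B$. Hence
\[
\frac1{4q}\sum_{i=1}^q\|f-a_if\|^2=\langle f,(1-\Pi)f\rangle\leq\max_{0\leq\lambda\leq1}\lambda^{2t}(1-\lambda)\leq\frac1{2t}.
\]
So $f$ changes by at most $M^{-2}$ along an edge of the Schreier graph. This graph is connected and has at least $M$ vertices. Thus for each vertex $\xi$ there are $M$ vertices on which $f\geq f(\xi)-1/M$. As $f$ has sum $1$, we get $f(\xi)\leq2/M$.

\smallskip\noindent\textsf{Claim 2:} The elements $\alpha W\beta$ and $\alpha'W'\beta'$ commute with probability at most $4/M$.

\smallskip
The intersection $G_M$ of all subgroups of index less than $M$ has finite index, since $G$ is finitely generated. Its centralizer $B$ has infinite index, for otherwise $B\cap G_M$ would be an abelian subgroup of finite index. An element outside $B$ has a centralizer of index at least $M$. Apply Claim 1 to $B$ and then to the centralizer of $\alpha W\beta$.

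\smallskip\noindent\textsf{Claim 3:} $p:=\Pr\big((\alpha WW'\beta)^2=\gamma\big)\leq(4/M)^{1/4}$.

\smallskip
Take independent copies $\xi_1,\xi_2$ of $\alpha W$ and $\eta_1,\eta_2$ of $W'\beta$. By two applications of the Cauchy--Schwarz inequality, all four elements $\xi_i\eta_j$ have square $\gamma$ with probability at least $p^4$. In that event put $u=\eta_1^{-1}\eta_2$. From $(\xi_i\eta_1u)^2=(\xi_i\eta_1)^2$ we get $(\xi_i\eta_1)^{-1}u(\xi_i\eta_1)=u^{-1}$ for $i=1,2$. So $\xi_1\xi_2^{-1}$ commutes with $\eta_1^{-1}\eta_2$. Conditioning on $\xi_2$ and $\eta_1$, Claim 2 gives $p^4\leq4/M$.

\smallskip
Claims 1 and 2 also hold for the distribution of $WW'$, by conditioning on the second factor. In particular $\Pr(WW'=1)\leq\frac12$. Let $c$ be $WW'$ conditioned to be non-trivial. The two probabilities in the lemma are then at most $16/M$ and $2(4/M)^{1/4}$, and we take $M$ large. The distribution of $c$ is rational and finitely supported, so it is that of a uniform term of a finite sequence.
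\end{proof}

Taking inverses shows that the same bounds hold with $c^{-1}$ in place of $c$.

We use the Local Lemma in the following form. Consider independent random variables and finitely many events, each determined by a specified set of at most nine variables. Suppose that for each variable the probabilities of the events involving it have sum at most $1/36$. Then with positive probability none of the events occurs. This follows from \cite[Lemma 5.1.1]{AS} by giving each event twice its probability as weight.

\begin{prop}\label{prop:good}
For a suitable sequence $c_1,\dots,c_n$ and all large multiples $A$ of $n$ there is a good $\kk$.
\end{prop}

\begin{proof}
Take the sequence from Lemma \ref{lem:measure} for an $\varepsilon$ which will depend only on $C$ and $r$. Let $A\geq1/\varepsilon$, and choose the tuples $\kk_v$ independently and uniformly.

Call a word \emph{unwanted} if it does not run around a triangle and is not of the form $ee$ or $eee$. Since $G$ is torsion-free, $ee$ and $eee$ have value $1$ only if $e$ does. So $\kk$ is good if no unwanted word has value $1$.

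We regard a word $w$ as given together with prescribed values of $\kk_v$ for its owners $v$. It is \emph{present} if these variables take the prescribed values. Its \emph{support} consists of its owners and its ends in $V$, and has at most nine elements. For unwanted $w$ let $\mathcal B_w$ be the event that $w$ is present and has value $1$. By \eqref{eq:s} it is determined by the variables $\kk_u$ with $u$ in the support.

Let $E$ be the set of edges occurring in $w$. By Lemma \ref{lem:free} every unwanted word falls under one of the following four cases.

\smallskip\noindent\textsf{Case 1:} An edge which occurs only once in $w$ has a free end $u$.

Condition on the presence of $w$, on all variables other than $\kk_u$, and on $k_{u,0}$. The value of $w$ has the form $\alpha g_u^{\pm1}\beta$ with $\alpha,\beta$ fixed. Since $z$ has infinite order, \eqref{eq:g} shows that $g_u$ is uniform on $A^L$ distinct elements. Hence $\Pr(\mathcal B_w)\leq A^{-L}\Pr(w\text{ present})$.

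\smallskip\noindent\textsf{Case 2:} Up to rotation $w=eef$, and $f$ has no free end.

By Lemma \ref{lem:free}(1), $f$ is an edge of $K$ and $e$ has a free end $u$. Each end of $f$ is $o$, an end of $e$, or the owner of $e$. Condition on everything except $k_{u,0}$. Then $s(f)$ is fixed and $s(e)=\alpha c^{\pm1}\beta$ with $c=c_{k_{u,0}}$. Lemma \ref{lem:measure} gives $\Pr(\mathcal B_w)\leq\varepsilon\Pr(w\text{ present})$.

\smallskip\noindent\textsf{Case 3:} $E$ is the set of sides of a triangle of $Z$.

At least two corners $x,y$ of this triangle lie in $V$ and are not owners of $w$. Read the labels around the triangle as $s_1,s_2,s_3$, starting at $x$ and with $s_3$ on the side from $y$ to $x$. Then $s_1s_2s_3=1$. After conditioning on everything except $k_{x,0}$ and $k_{y,0}$ we have
\[
s_1=\alpha c^{-1}\beta,\qquad s_2=\alpha'c'\beta'
\]
with $c,c'$ as in Lemma \ref{lem:measure}. Up to conjugation and inversion the value of $w$ is $s_1^{\pm1}s_2^{\pm1}s_3^{\pm1}$. Some exponent is negative, because $w$ is unwanted.

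If all exponents are negative, value $1$ means $s_1s_2=s_2s_1$. If only that of $s_i$ is negative, it means $s_i^2=1$. If exactly those of $s_i$ and $s_j$ are negative, it means $s_i^2s_j^2=1$. Recall that $s_3=(s_1s_2)^{-1}$. After fixing a suitable one of $c,c'$, an equation of the last two kinds prescribes the square of a two-sided translate of the other or of its inverse. So again $\Pr(\mathcal B_w)\leq\varepsilon\Pr(w\text{ present})$.

\smallskip\noindent\textsf{Case 4:} $E$ is exceptional, with owner $v$.

The diagonal in $E$ has label
\[
s(x_2,y_1)=s(x_2,v)\,s(o,y_1)\qquad\text{or}\qquad s(x_2,x_3)=s(x_2,o)\,s(o,x_3).
\]
After this substitution the value of $w$ is a product of labels of edges of $K$, in which $g_v$ occurs exactly once. The vertices involved do not depend on $k_{v,1}$. Group together the $A$ words which differ only in the prescribed value of $k_{v,1}$. They have the same support. When all other variables are fixed, at most one of them has value $1$, by \eqref{eq:g}. Summing over the group we get
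\[
\sum\Pr(\mathcal B_w)\leq A^{-1}\sum\Pr(w\text{ present})\leq\varepsilon\sum\Pr(w\text{ present}).
\]

\smallskip
We now add up these bounds. By \eqref{eq:V} the complex $Z(\kk)$ always has $O(A^{R+2})$ edges, and so $O(A^{3R+6})$ words. Since $L=3R+7$, the probabilities of all events from Case 1 have sum $O(1/A)$.

Fix $u\in V$ and consider the present words from Cases 2--4 with $u$ in their support. If such a word has no diagonal, each of its ends is $o$, $u$ or a neighbour of $u$. The number of these words is bounded in terms of $C$. Otherwise the word has a single owner $v$, and all its ends lie on $\tau_v$. In particular $u$ lies on $\tau_v$. For a given $v$ the number of these words is bounded in terms of the length of $\tau_v$, which is at most $C+4r(L+1)$.

The number of stems through $u$ is bounded in terms of $C$. Moreover $u$ lies on at most one petal. By Lemma \ref{lem:guide}(1) the expected number of tethers using this petal is at most $4C(L+1)$. Thus the expected number of words under consideration is at most a constant $C'$ which depends only on $C$ and $r$. In particular $C'$ is independent of $\varepsilon$, of the sequence $(c_i)$ and of $A$.

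So the probabilities of the events involving $\kk_u$ have sum at most $C'\varepsilon+O(1/A)$. For $\varepsilon=1/(72C')$ and large $A$ this is at most $1/36$, and the Local Lemma yields a good $\kk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a good $\kk$ by Proposition \ref{prop:good} and apply Proposition \ref{prop:fold}.
\end{proof}

The remaining groups are covered by a special case of the results of \cite{Za1}. We include the short argument.

\begin{lemma}\label{lem:flat}
A finitely generated torsion-free virtually abelian group $G$ has a contractible Rips complex.
\end{lemma}

\begin{proof}
By Bieberbach theory $G$ acts freely, properly and cocompactly by isometries on a Euclidean space. Identify $G$ with an orbit, and let $\rho>0$ be such that every point is within distance $\rho$ of it. Let $S$ be the set of non-trivial elements within distance $8\rho$ of $1$. We add the missing edges to the Cayley graph one at a time, in order of non-decreasing length.

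Let $xy$ be the edge being added. It has length $\lambda>8\rho$. Every common neighbour of $x$ and $y$ is within distance $\frac{\sqrt3}2\lambda$ of their midpoint. Choose $u\in G$ within distance $\rho$ of the midpoint. Then $u\neq x,y$. Since $\frac{\sqrt3}2\lambda+\rho<\lambda$, the vertex $u$ is already adjacent to $x$, to $y$ and to all their other common neighbours. So the link of $xy$ in the new clique complex is a cone, and adding $xy$ is a homotopy equivalence.

The set of lengths is discrete, and homotopy groups commute with increasing unions. Hence $\Delta(G,S)$ is homotopy equivalent to the full simplex on $G$. It is therefore contractible, and in particular $S$ generates $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F}]
If (2) holds, then $\Delta(G,S)/G$ is a finite classifying space. Assume (1). Then $G$ is finitely generated, and by Lemma \ref{lem:flat} we may assume that it is not virtually abelian. A finite CW complex is homotopy equivalent to a finite simplicial complex of the same dimension \cite[Theorem 2C.5]{Ha}. So $G$ has a finite simplicial classifying space. Apply Theorem \ref{thm:main} to its universal cover.
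\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Fn}]
A group is of type $F_n$ if and only if it acts freely and cocompactly on an $(n-1)$-connected complex. Type $FH$ is the same condition with an acyclic complex. As above, these complexes can be taken simplicial. So the Rips complexes in question exist by Theorem \ref{thm:main} or Lemma \ref{lem:flat}. The converse holds since $G$ acts freely and cocompactly on each of its Rips complexes.
\end{proof}

\section{Further examples and open questions}\label{sec:final}

Theorem \ref{thm:main} does not extend to all torsion-free groups.

\begin{example}\label{ex:Z}
Let $G=\ZZ=\langle t\rangle$. Let $X$ be the infinite cyclic cover of a triangulated presentation complex of $\langle a,t\mid tat^{-1}=a^2\rangle$. Then $H_1(X;\QQ)=\QQ$, and $t$ and $t^{-1}$ act on it by the two scalars $2$ and $\frac12$. On the other hand, $x\mapsto-x$ is an automorphism of every $\Delta(\ZZ,S)$, and it conjugates the action of $t$ to that of $t^{-1}$. So no Rips complex of $\ZZ$ is equivariantly homotopy equivalent to $X$.
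\end{example}

\begin{example}
Bestvina and Brady \cite{BB} constructed torsion-free groups of type $FH$ which are not finitely presented. By Corollary \ref{cor:Fn} such a group has an acyclic Rips complex, although none of its Rips complexes is simply connected.
\end{example}

The complex in Example \ref{ex:Zn} is homeomorphic to $\RR^n$. The complexes from Theorem \ref{thm:main} have the right dimension, but our construction does not produce manifolds. Lemma \ref{lem:flat} does not control the dimension.

\begin{ques}
Let $M$ be a closed aspherical PL manifold. Is some Rips complex of $\pi_1(M)$ homeomorphic to the universal cover of $M$?
\end{ques}

We used the absence of torsion for the freeness of the actions, for the element $z$ of infinite order, and to dispose of the words $ee$ and $eee$. Our proof does not cover groups with torsion.

\begin{ques}
Does every group which acts properly and cocompactly on a contractible simplicial complex have a contractible Rips complex?
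\end{ques}

\end{document}
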